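\documentclass[11pt, a4paper]{amsbook}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\providecommand{\A}{\mathbf A}
\providecommand{\Z}{\mathbf Z}
\providecommand{\Q}{\mathbf Q}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathscr O}
\renewcommand{\phi}{\varphi}
\providecommand{\Br}{\operatorname{Br}}
\providecommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{chapter}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{chapter}

\title{Rational Surfaces with Infinitely Many $R$-Equivalence Classes}
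\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth, projective, geometrically rational surface over a
finitely generated field of characteristic zero can have infinitely many
$R$-equivalence classes of rational points. Our examples are unirational conic
bundles, and they exist over a finite extension of every finitely generated
field of positive transcendence degree over $\Q$. We separate the classes by
reduction to an imperfect field of characteristic $2$, where derivations rule
out horizontal rational curves. We produce the points by iterating a lift of
Frobenius that preserves the Brauer class of the conic bundle.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\chapter*{Introduction}

Let $K$ be a field of characteristic zero and let $X$ be a smooth projective
variety over $K$. Two points of $X(K)$ are \emph{directly $R$-equivalent} if
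they are the images of $0$ and $\infty$ under a $K$-morphism $\P^1_K\to X$.
The equivalence relation that this generates is Manin's
\emph{$R$-equivalence} \cite{Manin}, and its set of classes is written
$X(K)/R$. The variety $X$ is \emph{geometrically rational} if it is birational
to a projective space over an algebraic closure of $K$.

This paper is about the following question: If $K$ is finitely generated over
$\Q$ and $X$ is a geometrically rational surface, must $X(K)/R$ be finite?

Two coarser equivalence relations on such a surface are known to have finitely
many classes. Suppose that $X(K)$ is nonempty. Colliot-Th\'el\`ene proved that
the group $A_0(X)$ of zero-cycles of degree zero modulo rational equivalence is
finite \cite[Theorem A]{CT83}. Colliot-Th\'el\`ene and Sansuc proved that
$X(K)$ is the union of the images of the rational points of finitely many
universal torsors \cite[\S2.7]{CS87}.

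They also asked whether a universal torsor with a rational point is always
$K$-rational; see \cite[\S2.8]{CS87} and \cite[Probl\`eme 5.2]{CT22}. Whenever
the answer is yes, $X(K)/R$ is finite. This is the case for Ch\^atelet surfaces
\cite{CSS87}, for conic bundles with four singular geometric fibers
\cite{CSk87}, and, by recent work of Tschinkel and Zhang, for del Pezzo
surfaces of degree $4$ \cite{TZ26}. Over a local field, Koll\'ar proved
finiteness for all smooth projective rationally connected varieties
\cite{Kollar99}.

In the opposite direction, Koll\'ar constructed smooth unirational quartic
hypersurfaces over $\Q(t)$, of every dimension at least $5$, with infinitely
many $R$-equivalence classes \cite[\S5]{Kollar04}. His quartics specialize at
$t=0$ to a sum of squares of quadrics, whose rational points are confined to
the common zeros of the quadrics. He arranges for these common zeros to have an
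elliptic curve of positive rank as a connected component.

For surfaces, the recent preprint \cite{Torsors26} answers the question of
Colliot-Th\'el\`ene and Sansuc in the negative, over $\Q(t)$ among other
fields, and shows that universal torsors need not parametrize the
$R$-equivalence classes. So the expected proof of finiteness is not available
in general. To our knowledge, finiteness itself has remained open for surfaces
over finitely generated fields. We show that it fails.

\begin{theorem}[=Theorem \ref{main}]
\label{IntroThm1}
Let $F$ be a finitely generated field of characteristic zero that is not a
number field. Then there exist a finite extension $K$ of $F$ and a smooth,
projective, geometrically rational surface $X$ over $K$ such that
\begin{enumerate}
\item $X$ is fibered in conics over $\P^1_K$ and is unirational over $K$; and
\item the set $X(K)/R$ is infinite.
\end{enumerate}
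\end{theorem}

\begin{corollary}
Let $X$ be as in Theorem \ref{IntroThm1}.
\begin{enumerate}
\item There are infinitely many points of $X(K)$, no two of them
$R$-equivalent, that are all rationally equivalent and all lift to the same
universal torsor.
\item There is no finite collection of morphisms $V_i\to X$, with each $V_i$
open in an affine space over $K$, such that the images of the sets $V_i(K)$
cover $X(K)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from the two finiteness theorems quoted above by the
pigeonhole principle. For (2), join two points of $V_i(K)$ by a line. The
induced rational map from the line to $X$ extends to $\P^1_K$, so the image of
$V_i(K)$ lies in one $R$-equivalence class.
\end{proof}

For $F=\Q(t)$, the surface is a smooth projective model of
\begin{equation*}
y^2-(1+4x^7+4x^{-7})z^2=\bigl(6+(2t+4)x^8\bigr)(1-2x^{-7})(1-2tx^7),
\end{equation*}
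and the $x$-coordinates of the inequivalent points form the orbit of $t$ under
\begin{equation*}
\phi(x)=\frac{x^8-2x}{1-2tx^7}.
\end{equation*}
The field $K$ is then the function field of a curve over a number field. We do
not know whether there is an example over $\Q(t)$ itself. Our method needs an
imperfect residue field, so it does not apply to number fields, where the
question remains open.

The proof of Theorem \ref{IntroThm1} has two halves. The first is an invariant
of $R$-equivalence classes. In its statement, rational functions are reduced
using the Gauss valuation.

\begin{theorem}[=Theorem \ref{specialization}]
\label{IntroThm2}
Let $K$ be a field of characteristic zero with a valuation $v$, value group
$\Gamma$ and residue field $k$ of characteristic $2$. Let $\pi,t\in K^\times$
and $g\in K(x)$. Suppose that
\begin{enumerate}
\item $v(\pi)\notin 2\Gamma$;
\item $t$ is a unit whose residue $\bar t$ is not a square in $k$; and
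\item $g/\pi$ is integral with reduction $1+\bar t x^8$.
\end{enumerate}
Let $\rho:X\to\P^1_K$ be a conic bundle associated to the pair
$(1+4x^7+4x^{-7},\,g)$. Then the composition
$X(K)\to \P^1(K)\to \P^1(k)$ is constant on $R$-equivalence classes.
\end{theorem}

Theorem \ref{IntroThm2} rests on Proposition \ref{anisotropic} below, which
says that a certain conic over $k(x)$ stays pointless after every nonconstant
substitution $x=\xi(s)$. Differentiating a hypothetical point shows that every
derivation kills $\xi$. Hence $\xi$ is a square, and its square root solves an
equation of the same shape, which leads to an infinite descent.

The idea of excluding rational curves by differential calculus on a reduction
modulo $p$ is due to Koll\'ar \cite{Kollar95}, and specialization of
$R$-equivalence is the tool used in \cite[\S5]{Kollar04}. Here the derivations
of the imperfect constant field play an essential role, as they do in Kato's
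theory of wild ramification \cite{Kato89}. For other obstructions to
unirationality that come from imperfect fields, see \cite{OS20}.

Over a field with many constants, such as $\mathbf C(s,t)$, Theorem
\ref{IntroThm2} immediately gives infinitely many classes; see Example
\ref{complex}. Over a finitely generated field, the difficulty is to find
points with infinitely many different reductions. This is the second half of
the proof. We show that the map $\phi$ displayed above, which reduces to
$x\mapsto x^8$, preserves the quaternion class of the conic bundle over a
suitable finite extension $K$. Consequently, if the conic over one point of an
orbit has a $K$-point, then so do the conics over all later points. The map
$\phi$ is modeled on the additive polynomial $x^8+\lambda x$ of Carlitz
\cite{Carlitz35}.

Chapter 1 contains the argument in characteristic $2$. Chapter 2 deduces
Theorem \ref{IntroThm2}, and Chapter 3 constructs the examples.

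\chapter{Conics in characteristic two}

\section{Derivations of a rational function field}

Let $k$ be a field of characteristic $2$. Let $L=k(s)$ be the function field of
$\P^1_k$. For a closed point $P\in\P^1_k$, let $\O_P$ be its local ring and
$\ord_P$ the normalized valuation. Derivations are not assumed to be
$k$-linear.

\begin{definition}
A derivation $D$ of $L$ is \textbf{standard} if either $D=d/ds$, or $D$ is the
extension of a derivation $k\to k$ determined by $Ds=0$. We use the same symbol
for a derivation of $k$ and for its standard extension.
\end{definition}

\begin{lemma}
\label{order}
Let $D$ be a standard derivation and $P$ a closed point. Then
$D(\O_P)\subseteq\O_P$, and $\ord_P(Dy)\ge\ord_P(y)-1$ for all $y\in L$.
\end{lemma}

\begin{proof}
The derivation $D$ preserves $k[s]$ and $k[s^{-1}]$, and therefore their
localizations. For the inequality, write $y\ne 0$ as a unit times a power of a
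uniformizer and apply the Leibniz rule.
\end{proof}

\begin{lemma}
\label{vanishing}
Let $\xi\in L\setminus k$ and let $D$ be a standard derivation. Suppose that
$\ord_P(D\xi)>2\ord_P(\xi)$ at every zero $P$ of $\xi$. Then $D\xi=0$.
\end{lemma}

\begin{proof}
The function $D(\xi^{-1})=\xi^{-2}D\xi$ is regular away from the zeros of
$\xi$, by Lemma \ref{order}. By hypothesis, it is regular and vanishes at the
zeros of $\xi$. Since $\xi$ has at least one zero, $D(\xi^{-1})$ is a regular
function on $\P^1_k$ that vanishes somewhere. Hence it is zero.
\end{proof}

\begin{lemma}
\label{square}
Let $\xi\in L$. If every standard derivation kills $\xi$, then $\xi$ is a
square in $L$.
\end{lemma}

\begin{proof}
Write $\xi=A/B$ with $A,B\in k[s]$ coprime and $B$ monic. Let $D$ be standard.
From $B\cdot DA=A\cdot DB$ we see that $B$ divides $DB$. As $B$ is monic,
$\deg DB<\deg B$. Thus $DB=0$, and then $DA=0$.

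Taking $D=d/ds$ shows that $A$ and $B$ are polynomials in $s^2$. Their
coefficients are killed by all derivations of $k$, so are squares
\cite[\S26]{Matsumura}. Therefore $A$ and $B$ are squares.
\end{proof}

\section{Conics without rational multisections}

Let $k$ and $L$ be as above. Let
\begin{equation*}
h(x):=x^7+x^{-7}.
\end{equation*}

\begin{definition}
Two elements $a,b\in k$ are \textbf{$2$-independent} if $[k^2(a,b):k^2]=4$.
\end{definition}

Let $a,b\in k$ be $2$-independent. They are part of a $2$-basis of $k$, so
there is a derivation $D_a$ of $k$ with $D_a(a)=1$ and $D_a(b)=0$
\cite[\S26]{Matsumura}.

\begin{lemma}
\label{local-estimate}
Let $m\ge 4$ be an even integer. Let $\xi\in L\setminus k$ and $y,z\in L$
satisfy
\begin{equation}
\label{affine-conic}
y^2+y+(a+b\xi^m)z^2=h(\xi).
\end{equation}
Let $P$ be a zero of $\xi$ of order $e$. Then
\begin{enumerate}
\item $\ord_P(y)\ge-4e$ and $\ord_P(z)\ge-4e$; and
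\item $\ord_P(D\xi)\ge 3e$ for every standard derivation $D$ with $Da=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G:=a+b\xi^m$. This is a unit at $P$, and $D_aG=1$ because $m$ is even.
Let $N:=-\min(\ord_P y,\ord_P z)$. To prove (1), we may assume that $N\ge2$.
We claim that
\begin{equation}
\label{no-cancellation}
\ord_P(y^2+Gz^2)\le 1-2N.
\end{equation}
If $\ord_P y\ne\ord_P z$, then the left-hand side equals $-2N$. Otherwise,
write $y^2+Gz^2=z^2\bigl((y/z)^2+G\bigr)$. The derivation $D_a$ sends
$(y/z)^2+G$ to $1$, so this element has order at most $1$ by Lemma
\ref{order}. This proves the claim.

Since $N\ge2$, we have $1-2N<-N\le\ord_P(y)$. Hence (\ref{affine-conic}) and
(\ref{no-cancellation}) give
\begin{equation*}
-7e=\ord_P h(\xi)=\ord_P(y^2+Gz^2)\le 1-2N.
\end{equation*}
Thus $N\le(7e+1)/2\le4e$, which is (1).

Now let $D$ be standard with $Da=0$. Applying $D$ to (\ref{affine-conic})
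yields
\begin{equation*}
Dy+(Db)\,\xi^m z^2=(\xi^6+\xi^{-8})\,D\xi.
\end{equation*}
By (1) and Lemma \ref{order}, the two terms on the left have orders at least
$-4e-1$ and $me-8e$. Both numbers are at least $-5e$. The factor
$\xi^6+\xi^{-8}$ has order $-8e$, so (2) follows.
\end{proof}

\begin{proposition}
\label{anisotropic}
Let $m\ge4$ be an even integer and let $\xi\in L\setminus k$. Then the
quadratic form
\begin{equation*}
Y^2+YW+h(\xi)W^2+(a+b\xi^m)Z^2
\end{equation*}
has no nontrivial zero over $L$.
\end{proposition}

\begin{proof}
The element $a+b\xi^m$ is not a square, since $D_a$ does not kill it. So a
nontrivial zero has $W\ne0$ and gives a solution of (\ref{affine-conic}).
Suppose that a solution exists for some pair $(m,\xi)$, and choose the pair so
that the degree of $\xi:\P^1_k\to\P^1_k$ is minimal.

By Lemmas \ref{local-estimate} and \ref{vanishing}, every standard derivation
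that kills $a$ also kills $\xi$. This includes $d/ds$. Next, rewrite
(\ref{affine-conic}) as
\begin{equation*}
y^2+y+(b+a\xi^{-m})(\xi^{m/2}z)^2=h(\xi^{-1}).
\end{equation*}
The same two lemmas, applied to $(b,a,\xi^{-1})$ in place of $(a,b,\xi)$, show
that every standard derivation that kills $b$ also kills $\xi$. In particular,
$D_a\xi=0$. An arbitrary derivation $D$ of $k$ is the sum of $(Da)D_a$ and a
derivation that kills $a$. Therefore all standard derivations kill $\xi$.

By Lemma \ref{square}, we have $\xi=\eta^2$ for some $\eta\in L\setminus k$.
Then $h(\xi)=h(\eta)^2$, so $y':=y+h(\eta)$ satisfies
\begin{equation*}
(y')^2+y'+(a+b\eta^{2m})z^2=h(\eta).
\end{equation*}
This is a solution for the pair $(2m,\eta)$. Since $\deg\eta<\deg\xi$, it
contradicts minimality.
\end{proof}

\chapter{Specialization of $R$-equivalence}

\section{Gauss valuations}

Let $K$ be a field with a valuation $v$, of arbitrary rank. Let $\O$ be the
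valuation ring, $\Gamma$ the value group and $k$ the residue field. Scaling
homogeneous coordinates defines a reduction map $\P^1(K)\to\P^1(k)$.

\begin{definition}
The \textbf{Gauss valuation} on $K(x)$ is the extension of $v$ given on
polynomials by $v(\sum c_ix^i)=\min_i v(c_i)$. Its value group is $\Gamma$ and
its residue field is $k(x)$. A function $r\in K(x)$ is \textbf{integral} if
$v(r)\ge0$. In that case its image $\bar r\in k(x)$ is its
\textbf{reduction}.
\end{definition}

\begin{remark}
\label{substitution}
Let $r\in K(x)$ and $\xi\in K(s)$ be integral, and suppose that
$\bar\xi\notin k$. Then $r(\xi)$ is integral with reduction
$\bar r(\bar\xi)$. Indeed, we may write $r=A/B$ with $A,B\in\O[x]$ and
$\bar B\ne0$, and $\bar B(\bar\xi)\ne0$ because $\bar\xi$ is transcendental
over $k$.
\end{remark}

\begin{lemma}
\label{divisible}
There exists an algebraic extension of the valued field $K$ that has divisible
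value group and residue field $k$.
\end{lemma}

\begin{proof}
Extend $v$ to an algebraic closure of $K$. By Zorn's lemma, there is a subfield
$K'$ containing $K$ that is maximal among those with residue field $k$. Suppose
that $c\in K'^\times$ and that $v(c)$ is not divisible by a prime $\ell$ in the
value group of $K'$. Adjoining an $\ell$th root of $c$ gives an extension of
degree at most $\ell$ and ramification index at least $\ell$. Its residue
degree is therefore $1$, contrary to maximality.
\end{proof}

\begin{lemma}
\label{newton}
Suppose that $\Gamma$ is divisible. Let $\xi\in K(s)$ be such that $\xi(0)$ and
$\xi(\infty)$ have different reductions in $\P^1(k)$. Then there exists
$c\in K^\times$ such that $\xi(cs)$ is integral with nonconstant reduction.
\end{lemma}

\begin{proof}
Write $\xi=A/B$ with $A=\sum A_ls^l$ and $B=\sum B_ls^l$ coprime, and let
$n=\max(\deg A,\deg B)$. Let $u_l:=(A_l,B_l)\in K^{\oplus 2}$ and
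$v(u_l):=\min(v(A_l),v(B_l))$. The vectors $u_0$ and $u_n$ are nonzero, and
they are homogeneous coordinates for $\xi(0)$ and $\xi(\infty)$.

Consider the lower convex hull of the points $(l,v(u_l))$ with $u_l\ne0$. Its
first and last vertices have abscissas $0$ and $n$. By hypothesis, there are
consecutive vertices, with abscissas $i<j$, such that the points of $\P^1(K)$
defined by $u_i$ and $u_j$ have different reductions. Choose $c$ with
\begin{equation*}
v(c)=\frac{v(u_i)-v(u_j)}{j-i}.
\end{equation*}
Then $v(c^lu_l)$ attains its minimum both at $l=i$ and at $l=j$.

Divide $A(cs)$ and $B(cs)$ by one scalar whose valuation is this minimum. We
obtain two polynomials over $\O$. The coefficient vectors of their reductions
in degrees $i$ and $j$ are linearly independent. Hence the two reductions are
linearly independent over $k$, and their quotient is nonconstant.
\end{proof}

\section{Conic bundles with wild reduction}

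Let $K$ be a field of characteristic zero.

\begin{definition}
\label{conic-bundle}
Let $f,g\in K(x)^\times$. Let $U\subseteq\A^1_K$ be the open subset on which
$f$ and $g$ are both invertible. A \textbf{conic bundle associated to $(f,g)$}
is a smooth, projective, connected surface $X$ with a morphism
$\rho:X\to\P^1_K$ whose restriction over $U$ is
\begin{equation*}
\{Y^2-fW^2=gZ^2\}\subset\P^2\times U.
\end{equation*}
\end{definition}

\begin{remark}
\label{conic-facts}
Such a surface exists by resolution of singularities, and it is geometrically
rational by Tsen's theorem. Its fiber over $c\in U(K)$ has a $K$-point if, and
only if, the quaternion class $(f(c),g(c))$ is zero in $\Br(K)$.
\end{remark}

\begin{theorem}
\label{specialization}
Let $v$ be a valuation on $K$ with value group $\Gamma$ and residue field $k$
of characteristic $2$. Let $\pi,t\in K^\times$ and $g\in K(x)$. Suppose that
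\begin{enumerate}
\item $v(\pi)\notin 2\Gamma$;
\item $t$ is a unit whose residue $\bar t$ is not a square in $k$; and
\item $g/\pi$ is integral with reduction $1+\bar t x^8$.
\end{enumerate}
Let $\rho:X\to\P^1_K$ be a conic bundle associated to $(1+4h,g)$, where
$h=x^7+x^{-7}$. Then the composition $X(K)\to \P^1(K)\to \P^1(k)$ is constant
on $R$-equivalence classes.
\end{theorem}

\begin{proof}
We first enlarge $K$. Let $a$ be an indeterminate and give $K(a)$ the Gauss
valuation. Since $v(\pi a)\notin2\Gamma$, the extension $K(a,\sqrt{\pi a})$ of
$K(a)$ has ramification index $2$, so its residue field is $k(a)$. By Lemma
\ref{divisible}, it has an extension $K'$ with divisible value group and
residue field $k':=k(a)$.

Let $g':=ag/\pi$. It differs from $g$ by a square in $K'$, and its reduction is
$a+bx^8$, where $b:=a\bar t$. The elements $a$ and $b$ are $2$-independent in
$k'$. Indeed, $k'^2=k^2(a^2)$ does not contain $\bar t$, and
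$k'^2(\bar t)\subseteq k(a^2)$ does not contain $a$.

Let $\gamma:\P^1_K\to X$ be a morphism and let $\xi:=\rho\circ\gamma$. We must
show that $\xi(0)$ and $\xi(\infty)$ have the same reduction. Suppose that they
do not. By Lemma \ref{newton}, after extending scalars to $K'$ and rescaling
the coordinate $s$ on the source, we may assume that $\xi\in K'(s)$ is integral
and that $\bar\xi\notin k'$.

The generic point of $\P^1$ maps into $\rho^{-1}(U)$. Hence there is a nonzero
triple $(Y_0,W,Z_0)$ over $K'(s)$ such that
\begin{equation*}
Y_0^2-(1+4h(\xi))W^2=g'(\xi)Z_0^2.
\end{equation*}
Substituting $Y_0=2Y+W$ and $Z_0=2Z$ and dividing by $4$, we obtain
\begin{equation*}
Y^2+YW-h(\xi)W^2=g'(\xi)Z^2.
\end{equation*}
Scale $(Y,W,Z)$ so that the minimum of the three Gauss valuations is zero. By
Remark \ref{substitution}, its reduction is a nontrivial zero over $k'(s)$ of
the form
\begin{equation*}
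Y^2+YW+h(\bar\xi)W^2+(a+b\bar\xi^8)Z^2.
\end{equation*}
This contradicts Proposition \ref{anisotropic}.
\end{proof}

\begin{example}
\label{complex}
Let $\pi$ and $t$ be indeterminates and suppose that
$\mathbf C(\pi,t)\subseteq K\subseteq\mathbf C(t)((\pi))$. Extend the $2$-adic
valuation of $\Q$ to $\mathbf C$, using the Gauss valuation on a transcendence
basis, so that the residue field is uncountable. Pass to the Gauss valuation on
$\mathbf C(t)$ and compose it with the $\pi$-adic valuation. The resulting
valuation on $K$ satisfies the hypotheses of Theorem \ref{specialization} with
$g=\pi(1+tx^8)$.

For every unit $c\in\mathbf C$, the number $1+4h(c)$ is a nonzero square, so
the fiber of $X$ over $c$ has a $K$-point. Hence $X(K)/R$ is uncountable.
\end{example}

\chapter{Infinitely many classes}

\section{Residues of quaternion classes}

Let $K$ be a field of characteristic zero. We recall the facts about
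$\Br(K(x))$ that we need. Proofs can be found in \cite[Chapters 6 and 7]{GS06}.

For each closed point $P\in\P^1_K$ with residue field $\kappa(P)$, there is a
residue homomorphism
\begin{equation*}
\partial_P:\Br(K(x))[2]\to\kappa(P)^\times/\kappa(P)^{\times2}.
\end{equation*}

\begin{proposition}
\label{residue-facts}
Let $\alpha\in\Br(K(x))[2]$.
\begin{enumerate}
\item If $\alpha=(f,g)$, $m=\ord_Pf$ and $n=\ord_Pg$, then $\partial_P\alpha$
is the class of the value at $P$ of $(-1)^{mn}f^n/g^m$.
\item If $\phi:\P^1_K\to\P^1_K$ is nonconstant and maps $Q$ to $P$ with
ramification index $e$, then $\partial_Q(\phi^*\alpha)$ is the image of
$(\partial_P\alpha)^e$ in $\kappa(Q)^\times/\kappa(Q)^{\times2}$.
\item \textup{(Faddeev)} If all residues of $\alpha$ are trivial, then $\alpha$
comes from $\Br(K)$.
\end{enumerate}
\end{proposition}

\begin{remark}
\label{evaluation}
Let $c\in\P^1(K)$. A class $\alpha$ with trivial residue at $c$ has a
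\textbf{value} $\alpha(c)\in\Br(K)$, which is additive in $\alpha$. A class
from $\Br(K)$ is its own value. If $f$ and $g$ are invertible at $c$, the value
of $(f,g)$ is $(f(c),g(c))$.
\end{remark}

\section{A Brauer class invariant under a lift of Frobenius}

Let $F$ be a field of characteristic zero with a discrete valuation $v$ whose
residue field is imperfect of characteristic $2$. Let $\pi\in F$ be a
uniformizer. Let $t\in F$ be a unit whose residue $\bar t$ is not a square.

Let $E$ be the fraction field of a strict henselization of the valuation ring
of $F$. It is algebraic over $F$, and $\pi$ is a uniformizer of $E$. The
residue field of $E$ is a separable closure of that of $F$, so $\bar t$ is
still not a square in it. The valuation $v$ extends uniquely to each finite
extension of $E$.

\begin{lemma}
\label{one-plus-four}
Let $E'$ be a finite extension of $E$ and let $z\in E'$ satisfy $v(z)\ge0$.
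Then $1+4z$ is a nonzero square in $E'$.
\end{lemma}

\begin{proof}
The field $E'$ is henselian with separably closed residue field. Hence the
equation $y^2+y=z$, whose reduction is separable, has a solution in $E'$. The
unit $1+4z$ equals $(1+2y)^2$.
\end{proof}

\begin{construction}
\label{construction}
Let $\lambda:=\pi$ and $\mu:=\pi t$. Define three elements of $F(x)$ by
\begin{align*}
f&:=1+4(x^7+x^{-7}),\\
g&:=\bigl((\lambda+4)+(\mu+4)x^8\bigr)(1-\lambda x^{-7})(1-\mu x^7),\\
\phi&:=\frac{x^8-\lambda x}{1-\mu x^7}.
\end{align*}
Let $\alpha:=(f,g)\in\Br(F(x))$. We use the same letter for its images under
extensions of $F$. Let
\begin{equation*}
d_\lambda:=1+4/\lambda\qquad\text{and}\qquad d_\mu:=1+4/\mu.
\end{equation*}
Let $S_0$ and $S_\infty$ be the following sets of closed points of $\P^1_E$:
\begin{equation*}
S_0:=\{0\}\cup\{x^7=\lambda\},\qquad
S_\infty:=\{\infty\}\cup\{\mu x^7=1\}.
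\end{equation*}
\end{construction}

\begin{remark}
\label{basic}
We have
\begin{equation}
\label{inequality}
0<v(\lambda)=v(\mu)\le v(2).
\end{equation}
Thus $d_\lambda$ and $d_\mu$ are units with residue $1$, and
$v(\lambda+4)=v(\mu+4)=v(\lambda)$. The function $g/\pi$ is integral with
reduction $1+\bar tx^8$.

The numerator and denominator of $\phi$ are coprime, since $\lambda\mu\ne1$. So
$\phi$ has degree $8$, with $\phi^{-1}(0)=S_0$ and
$\phi^{-1}(\infty)=S_\infty$, and it is unramified at the points of these two
sets.
\end{remark}

\begin{remark}
\label{symmetry}
Consider the operation that replaces $x$ by $x^{-1}$ and exchanges $\lambda$
and $\mu$. It fixes $f$, multiplies $g$ by the square $x^{-8}$, replaces $\phi$
by $1/\phi$, and exchanges $S_0$ with $S_\infty$. The proofs of the next two
lemmas use nothing about $\lambda$ and $\mu$ beyond (\ref{inequality}), so we
may appeal to this symmetry in them.
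\end{remark}

\begin{lemma}
\label{residues}
Let $P\in\P^1_E$ be a closed point. Modulo squares,
\begin{equation*}
\partial_P\alpha=
\begin{cases}
d_\lambda&\text{if }P\in S_0,\\
d_\mu&\text{if }P\in S_\infty,\\
1&\text{otherwise.}
\end{cases}
\end{equation*}
\end{lemma}

\begin{proof}
At $P=0$, the functions $f$ and $g$ both have order $-7$, with leading
coefficients $4$ and $-\lambda(\lambda+4)$. So the residue is the class of
$\lambda(\lambda+4)=\lambda^2d_\lambda$. The case $P=\infty$ follows by
symmetry.

Let $P\ne0,\infty$ and let $c\in\kappa(P)$ be the value of $x$ at $P$. By
symmetry, we may assume that $v(c)\ge0$. If $v(c)=0$, then $f(c)$ is a nonzero
square by Lemma \ref{one-plus-four}, so the residue is trivial.

Suppose that $v(c)>0$. Then the first and third factors of $g$ do not vanish at
$P$. Hence $f$ and $g$ are both invertible at $P$, and the residue is trivial,
unless $c^7=\lambda$ or $f(c)=0$.

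If $c^7=\lambda$, then $g$ has a simple zero at $P$ and
\begin{equation*}
f(c)=d_\lambda+4\lambda=d_\lambda\,(1+4\lambda/d_\lambda).
\end{equation*}
By Lemma \ref{one-plus-four}, the residue is the class of $d_\lambda$.

If $f(c)=0$, then $c^7=-4(1+c^{14})$, so $v(c^7)=v(4)$. Moreover,
\begin{equation*}
1-\lambda c^{-7}=\frac{\lambda+4+4c^{14}}{4(1+c^{14})},
\end{equation*}
and therefore
\begin{equation*}
g(c)=\Bigl(\frac{\lambda+4}{2}\Bigr)^2
\Bigl(1+\frac{\mu+4}{\lambda+4}\,c^8\Bigr)
\Bigl(1+\frac{4}{\lambda+4}\,c^{14}\Bigr)
\frac{1-\mu c^7}{1+c^{14}}.
\end{equation*}
Apart from the initial square, each factor is congruent to $1$ modulo $c^7$,
that is, modulo $4$. So $g(c)$ is a nonzero square by Lemma
\ref{one-plus-four}, and the residue is trivial.
\end{proof}

In characteristic $2$, the element $w=u+u^2+u^4$ satisfies $w^2+w=u^8+u$. The
next lemma uses a $2$-adic approximation to this identity.

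\begin{lemma}
\label{splitting}
Let $Q\in\P^1_E$ be a closed point.
\begin{enumerate}
\item If $\phi(Q)\in S_0\setminus\{0\}$, then $d_\lambda$ is a square in
$\kappa(Q)$.
\item If $\phi(Q)\in S_\infty\setminus\{\infty\}$, then $d_\mu$ is a square in
$\kappa(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, it is enough to prove (1). Let $c\in\kappa(Q)$ be the value of $x$
at $Q$. Let $r:=\phi(c)$, so that $r^7=\lambda$, and let $u:=c/r\in\kappa(Q)$.
Dividing the equation $c^8-\lambda c=r(1-\mu c^7)$ by $\lambda r$ gives
\begin{equation*}
1/\lambda=u^8-u+\mu u^7.
\end{equation*}
It follows that $v(u)<0$, and then that $v(u)=-v(\lambda)/8$.

Let $w:=u+u^2+u^4$. Expanding $w^2$, we find that
\begin{equation*}
u^8-u=w^2+w-2(u+u^2+u^3+u^4+u^5+u^6).
\end{equation*}
Hence
\begin{equation*}
d_\lambda=(1+2w)^2+4z,\qquad\text{where}\qquad
z:=\mu u^7-2(u+u^2+\dotsb+u^6).
\end{equation*}
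By (\ref{inequality}), the three numbers
\begin{equation*}
v(2w)=v(2)-\tfrac12v(\lambda),\qquad
v(\mu u^7)=\tfrac18v(\lambda),\qquad
v(2u^6)=v(2)-\tfrac34v(\lambda)
\end{equation*}
are positive. So $1+2w$ is a unit and $v(z)>0$. By Lemma \ref{one-plus-four},
the quotient $d_\lambda/(1+2w)^2$ is a square.
\end{proof}

\begin{lemma}
\label{units}
Let $c\in E$ be a unit. Then
\begin{enumerate}
\item $\phi(c)$ is a unit with residue $\bar c^{\,8}$; and
\item $f$ and $g$ are invertible at $c$, and $f(c)$ is a square in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\lambda$ and $\mu$ have positive valuation. The claim
about $f$ is Lemma \ref{one-plus-four}. The residue of $g(c)/\pi$ is
$1+\bar t\bar c^{\,8}$, which is nonzero because $\bar t$ is not a square.
\end{proof}

\begin{proposition}
\label{invariance}
The equality $\phi^*\alpha=\alpha$ holds in $\Br(E(x))$.
\end{proposition}

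\begin{proof}
We first compare residues at a closed point $Q\in\P^1_E$, using Proposition
\ref{residue-facts}\,(2) and Lemma \ref{residues}. Let $P:=\phi(Q)$.

If $P=0$, then $Q\in S_0$ and $\phi$ is unramified at $Q$. So
$\partial_Q(\phi^*\alpha)$ and $\partial_Q\alpha$ are both the class of
$d_\lambda$. Likewise, if $P=\infty$, both are the class of $d_\mu$.

If $P\ne0,\infty$, then $Q\notin S_0\cup S_\infty$, so $\partial_Q\alpha$ is
trivial. The class $\partial_P\alpha$ is either trivial already or becomes
trivial in $\kappa(Q)$ by Lemma \ref{splitting}. So
$\partial_Q(\phi^*\alpha)$ is trivial as well.

By Proposition \ref{residue-facts}\,(3), the difference $\phi^*\alpha-\alpha$
comes from $\Br(E)$. It therefore equals its value at $x=1$. By Lemma
\ref{units}, this value is
\begin{equation*}
\bigl(f(\phi(1)),g(\phi(1))\bigr)-\bigl(f(1),g(1)\bigr),
\end{equation*}
and both terms are zero because their first entries are squares.
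\end{proof}

\section{Surfaces over finitely generated fields}

Let $F$, $E$, $f$, $g$ and $\phi$ be as in the previous section. Let
$\rho:X\to\P^1_F$ be a conic bundle associated to $(f,g)$.

The unirationality of conic bundles with a point over henselian fields goes
back to Yanchevski\u{\i} \cite{Yanchevskii85}. We deduce the case we need from
a theorem of Koll\'ar.

\begin{lemma}
\label{unirational}
The surface $X_E$ is unirational over $E$.
\end{lemma}

\begin{proof}
The field $E$ is henselian, hence large in the sense of \cite{Pop96}. By
\cite[\S4]{Kollar04}, every rational point of a smooth, projective, rationally
connected variety of dimension at least $3$ over a large field of
characteristic zero lies on a smooth rational curve, defined over that field,
along which the tangent bundle is ample.

Apply this to $X_E\times\P^1$ and a rational point above $x=1$, which exists by
Lemma \ref{units}. The resulting curve does not lie above $x=1$, since along
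that smooth fiber the tangent bundle has a trivial quotient. We thus obtain a
morphism $\P^1_E\to X_E$ whose composition with $\rho$ is nonconstant. The base
change of the conic bundle along this composition has a section. It is
therefore rational over $E$, and it dominates $X_E$.
\end{proof}

\begin{proposition}
\label{valued-main}
There exists a finite extension $K$ of $F$, contained in $E$, such that $X_K$
is unirational over $K$ and $X(K)/R$ is infinite.
\end{proposition}

\begin{proof}
The field $E$ is the union of its subfields that are finite over $F$. An
isomorphism of quaternion algebras over $E(x)$, a square root in $E$, and a
dominant rational map $\P^2_E\dashrightarrow X_E$ each involve only finitely
many elements of $E$. So by Proposition \ref{invariance} and Lemmas
\ref{units} and \ref{unirational}, there is one such subfield $K$ for which
\begin{enumerate}
\item $\phi^*\alpha=\alpha$ in $\Br(K(x))$;
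\item $f(t)$ is a square in $K$; and
\item $X_K$ is unirational over $K$.
\end{enumerate}

Define $c_0:=t$ and $c_{n+1}:=\phi(c_n)$. By Lemma \ref{units}, each $c_n$ is a
unit of $F$ with residue $\bar t^{\,8^n}$, and $f$ and $g$ are invertible at
$c_n$. By (2), we have $\alpha(c_0)=0$ in $\Br(K)$. By (1) and Remark
\ref{evaluation},
\begin{equation*}
\alpha(c_{n+1})=(\phi^*\alpha)(c_n)=\alpha(c_n)
\end{equation*}
in $\Br(K)$. Hence $\alpha(c_n)=0$ for all $n$, and there are points
$P_n\in X(K)$ with $\rho(P_n)=c_n$.

Since $\bar t$ is not a square, it is not algebraic over $\mathbf F_2$. So the
residues $\bar t^{\,8^n}$ are pairwise distinct. Since $K\subseteq E$, the
element $\pi$ is a uniformizer of $K$ and $\bar t$ is not a square in the
residue field of $K$. Together with Remark \ref{basic}, this verifies the
hypotheses of Theorem \ref{specialization} over $K$. By that theorem, no two of
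the points $P_n$ are $R$-equivalent.
\end{proof}

\begin{theorem}
\label{main}
Let $F$ be a finitely generated field of characteristic zero that is not a
number field. Then there exist a finite extension $K$ of $F$ and a smooth,
projective, geometrically rational surface $X$ over $K$ such that
\begin{enumerate}
\item $X$ is fibered in conics over $\P^1_K$ and is unirational over $K$; and
\item the set $X(K)/R$ is infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
The field $F$ is finite over $\Q(t_1,\dotsc,t_d)$ for some $d\ge1$. Give the
latter field the Gauss valuation that extends the $2$-adic valuation of $\Q$,
and choose an extension of it to $F$. This extension is discrete. Its residue
field is finite over $\mathbf F_2(t_1,\dotsc,t_d)$, hence imperfect. Now apply
Proposition \ref{valued-main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Carlitz35}
L. Carlitz, \emph{On certain functions connected with polynomials in a Galois
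field}, Duke Math. J. \textbf{1} (1935), 137--168.

\bibitem{CT83}
J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with
application to the Chow groups of rational surfaces}, Invent. Math.
\textbf{71} (1983), 1--20.

\bibitem{CT22}
J.-L. Colliot-Th\'el\`ene, \emph{Une liste de probl\`emes}, arXiv:2212.05791.

\bibitem{CS87}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les
vari\'et\'es rationnelles, II}, Duke Math. J. \textbf{54} (1987), 375--492.

\bibitem{CSS87}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer,
\emph{Intersections of two quadrics and Ch\^atelet surfaces, I and II},
J. Reine Angew. Math. \textbf{373} (1987), 37--107, and \textbf{374} (1987),
72--168.

\bibitem{CSk87}
J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{$R$-equivalence on
conic bundles of degree 4}, Duke Math. J. \textbf{54} (1987), 671--677.

\bibitem{GS06}
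P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology},
Cambridge University Press, 2006.

\bibitem{Kato89}
K. Kato, \emph{Swan conductors for characters of degree one in the imperfect
residue field case}, Contemp. Math. \textbf{83} (1989), 101--131.

\bibitem{Kollar95}
J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8}
(1995), 241--249.

\bibitem{Kollar99}
J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of
Math. \textbf{150} (1999), 357--367.

\bibitem{Kollar04}
J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci.
\textbf{40} (2004), 689--708.

\bibitem{Manin}
Yu. I. Manin, \emph{Cubic forms: algebra, geometry, arithmetic}, second
edition, North-Holland, 1986.

\bibitem{Matsumura}
H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{OS20}
K. Oguiso and S. Schr\"oer, \emph{Unirationality and geometric unirationality
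for hypersurfaces in positive characteristics}, arXiv:2002.09228.

\bibitem{Pop96}
F. Pop, \emph{Embedding problems over large fields}, Ann. of Math.
\textbf{144} (1996), 1--34.

\bibitem{Torsors26}
\emph{Stably irrational universal torsors over geometrically rational
surfaces}, preprint, arXiv:2612.51127.

\bibitem{TZ26}
Yu. Tschinkel and Zh. Zhang, \emph{Universal torsors over quartic del Pezzo
surfaces and stable rationality}, arXiv:2608.20029.

\bibitem{Yanchevskii85}
V. I. Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles and splitting
fields of simple central algebras}, Dokl. Akad. Nauk BSSR \textbf{29} (1985),
1061--1064.

\end{thebibliography}

\end{document}
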